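\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

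\begin{document}

\title{Anosov representations over almost every lamination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-elementary representation of a closed surface group into $\PSL(2,\C)$ is Anosov over an open set of measured geodesic laminations of full measure. Neither discreteness, faithfulness nor genericity is assumed. It follows that such a representation sends almost all simple closed curves to loxodromic elements, and that its energy grows at the largest possible rate along almost every Teichm\"uller ray.
\end{abstract}

\maketitle

\section{Introduction}

A representation of a hyperbolic group into a Lie group of rank $1$ is convex-cocompact when its orbit map sends all geodesics to uniform quasi-geodesics. Labourie's Anosov condition \cite{Lab} carries this idea to higher rank. Both conditions force the image to be discrete. Minsky's primitive-stable representations \cite{Min} showed that a useful theory remains when only some of the geodesics are tested, and Wang \cite{Wang} developed this into a theory of \emph{Anosov representations over closed subflows}, with dominated splittings, limit maps and stability.

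For a closed surface, the natural subflows are the geodesic laminations. Representations that are Anosov over one maximal lamination generalize the holonomies of pleated surfaces \cite{Bon96}, and were parametrized by Maloni--Martone--Mazzoli--Zhang \cite{MMMZ}. Those that are uniformly Anosov over all measured laminations are the \emph{simple Anosov} representations of Tholozan--Wang \cite{TW}.

This leads to a basic question: over which laminations is a given representation Anosov? For discrete faithful representations into $\PSL(2,\C)$, the work of Thurston and Bonahon \cite{Bon86} shows that cusps and ending laminations are the only obstructions to realizing a lamination. For a general non-elementary representation there is no quotient manifold to work in. The pants decomposition of Gallo--Kapovich--Marden \cite{GKM} produces some good laminations, but does not say how many there are. For the one-holed torus, the bad laminations were studied by Bowditch \cite{Bow} and by Tan--Wong--Zhang \cite{TWZ} as \emph{end invariants}. Ghazouani--Martin-Baillon \cite{GMB} call the analogous set the \emph{spectrum} of a representation into $\mathrm{SL}(2,\mathbb{R})$, and investigate it for the once-punctured torus.

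In this paper we show that the bad laminations are negligible, for every closed surface and every non-elementary representation.

Let $S$ be a closed oriented hyperbolic surface of genus $g\geqslant 2$, and let $\Gamma=\pi_1(S)$. We equip the sphere $\PML$ of projective measured laminations with the Lebesgue measure class given by the Thurston measure. For $\cN\subset\PML$, let $P_\cN\subset\partial^{(2)}\Gamma$ be the closure of the set of pairs of endpoints of lifted leaves of laminations in $\cN$. We say that $\rho:\Gamma\to\PSL(2,\C)$ is \emph{Anosov over $\cN$} if it is $1$-Anosov, in the sense of \cite{Wang}, over the subflow defined by $P_\cN$. We put
$$\cA(\rho)=\bigcup\{\cN\subset \PML\ |\ \cN\text{ is open and }\rho\text{ is Anosov over }\cN\}.$$
Thus $\rho$ is simple Anosov exactly when $\cA(\rho)=\PML$. We call $\rho$ \emph{elementary} if it preserves a point of $\Hh^3$, a point of $\partial\Hh^3$, or a geodesic.

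\begin{theorem}\label{MT1}
For a representation $\rho:\Gamma\to\PSL(2,\C)$, the following are equivalent.
\begin{itemize}
\item[(1).] $\rho$ is non-elementary;
\item[(2).] The open set $\cA(\rho)$ has full measure in $\PML$;
\item[(3).] $\rho$ is Anosov over some lamination that is both minimal and maximal.
\end{itemize}
\end{theorem}

The content of the theorem is (1)$\Rightarrow$(2). It applies, for instance, to representations with dense image, to non-elementary representations into $\PSL(2,\mathbb{R})$ of any Euler class, and to surjections onto closed hyperbolic $3$-manifold groups.

Let $\ell(\gamma)$ be the length of a closed geodesic $\gamma$ of $S$, and let $\ell_\rho(\gamma)$ be the translation length of $\rho(\gamma)$. Let $\Mod(S)$ be the mapping class group, and let $E_\rho$ be the energy function of $\rho$ on Teichm\"uller space (see Section \ref{energy}).

\begin{corollary}\label{MT2}
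Let $\rho:\Gamma\to\PSL(2,\C)$ be non-elementary.
\begin{itemize}
\item[(1).] For any simple closed geodesic $\gamma_0$ and $\epsilon>0$, there is $c>0$ such that
$$\liminf_{L\to\infty}\frac{\#\{\gamma\in\Mod(S)\gamma_0\ |\ \ell(\gamma)\leqslant L,\ \ell_\rho(\gamma)\geqslant c\,\ell(\gamma)\}}{\#\{\gamma\in\Mod(S)\gamma_0\ |\ \ell(\gamma)\leqslant L\}}\geqslant 1-\epsilon.$$
In particular, the proportion of these curves with loxodromic image tends to $1$.
\item[(2).] For almost every $\lambda\in\PML$ and every Teichm\"uller ray $(X_t)$ with vertical lamination $\lambda$, there is $C>0$ such that $C^{-1}e^{2t}\leqslant E_\rho(X_t)\leqslant Ce^{2t}$ for all $t\geqslant0$.
\end{itemize}
\end{corollary}

To prove Theorem \ref{MT1}, we follow a Teichm\"uller ray and re-mark $\rho$ whenever the ray returns to a compact part of moduli space. If the re-marked representation is definitely non-elementary at its own scale, then a definite proportion of the nearby directions lie in $\cA(\rho)$. Hence, along a typical ray directed outside $\cA(\rho)$, the re-marked representation has to approach the elementary locus. We exclude this in two steps. It cannot approach the bounded representations, because $1/E_\rho$ is superharmonic on Teichm\"uller discs. It cannot approach the solvable ones fast enough, because the same superharmonicity makes the energy grow exponentially.

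The superharmonicity is due to Kim--Wan--Zhang \cite{KWZ}, refining Toledo \cite{Tol}. Deriving growth from subharmonicity on Teichm\"uller discs is Forni's idea \cite{For} in the linear setting of the Hodge norm. The rescaled limits in Section \ref{opensets} go back to Morgan--Shalen \cite{MS}; see also Parreau \cite{Par}.

\begin{remark}
Theorem \ref{MT1} concerns almost all laminations. We do not settle the question of Tholozan--Wang \cite{TW} whether $\cA(\rho)=\PML$ forces $\rho$ to be quasi-Fuchsian. Its analogue fails in higher rank \cite{TW}, in $\mathrm{PU}(2,1)$ \cite{RA} and in $\mathrm{SO}(4,1)$ \cite{MW}. We also treat only $\PSL(2,\C)$. In higher dimension there are linear representations with infinite image under which every simple closed curve has finite order \cite{KS}.
\end{remark}

The paper is organized as follows. Section \ref{preliminaries} collects preliminaries and proves (3)$\Rightarrow$(1) in Theorem \ref{MT1}. In Section \ref{opensets}, we find open subsets of $\cA(\rho)$, uniformly in $\rho$. In Section \ref{energy}, we study the energy along Teichm\"uller discs. In Section \ref{transport}, we prove a density lemma for the Teichm\"uller flow. In Section \ref{growth}, we prove two opposite estimates on the energy and deduce Theorem \ref{MT1}. Section \ref{applications} contains the proof of Corollary \ref{MT2} and some examples.

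\section{Preliminaries}\label{preliminaries}

Unless another field is specified, representations take values in $\PSL(2,\C)$. For $\varphi\in\Mod(S)$, we write $\rho\varphi$ for the precomposition of $\rho$ with an automorphism representing $\varphi$. Then $\ell_{\rho\varphi}(\gamma)=\ell_\rho(\varphi\gamma)$ and $\cA(\rho\varphi)=\varphi^{-1}\cA(\rho)$. The letter $C$ denotes constants that may change from line to line.

\subsection{Anosov representations over laminations}

Let $o\in\Hh^3$ be the point fixed by $\mathrm{PSU}(2)$, so that $d(o,Ao)=2\log\Vert A\Vert$. Fix $x_0\in\widetilde S$. For each $x\in\widetilde S$, choose $u_x\in\Gamma$ with $d(x,u_xx_0)\leqslant\operatorname{diam}S$.

Let $P\subset\partial^{(2)}\Gamma$ be closed and $\Gamma$-invariant. By \cite[Theorem 1.1 and Remark 1.3]{Wang}, $\rho$ is Anosov over the subflow defined by $P$ if and only if there are $c,C>0$ such that
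\begin{equation}\label{qg}
d(\rho(u_x)o,\rho(u_y)o)\geqslant c\,d(x,y)-C
\end{equation}
whenever $x,y$ lie on a geodesic with endpoints in $P$. This condition is open in $\rho$. When it holds, the endpoints of the resulting quasi-geodesics are distinct and depend continuously on the point of $P$.

We will verify \eqref{qg} by the following standard local-to-global principle.

\begin{lemma}\label{localglobal}
Let $A\geqslant0$ and let $(y_i)_{i\in\mathbb{Z}}$ be a sequence in $\Hh^3$. If $d(y_i,y_{i+1})\geqslant 2A+10$ and the Gromov products satisfy $(y_{i-1}\cdot y_{i+1})_{y_i}\leqslant A$ for all $i$, then $d(y_i,y_j)\geqslant|i-j|$ for all $i,j$.
\end{lemma}

\begin{proposition}\label{converse}
An elementary representation is not Anosov over any lamination that is minimal and maximal.
\end{proposition}

\begin{proof}
Suppose that $\rho$ is Anosov over such a lamination $\lambda$. The vertices of a complementary ideal triangle are sent to three distinct accumulation points of $\rho(\Gamma)o$. So $\rho$ preserves neither a point of $\Hh^3$ nor a geodesic.

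Suppose that $\rho$ fixes $p\in\partial\Hh^3$. The lifted leaves with an endpoint sent to $p$ form a closed invariant set, and we claim that it is non-empty. Take a leaf $l$ with endpoints sent to $p^-$ and $p^+$, where $p^+\neq p$. Let $x\in l$ tend to the end corresponding to $p^+$. Seen from $\rho(u_x)o$, the visual distance between $p^-$ and $p$ tends to $0$. Thus $\rho(u_x)^{-1}p^-\to p$, and any limit of the leaves $u_x^{-1}l$ has an endpoint sent to $p$. By minimality, every leaf has an endpoint sent to $p$. This is impossible for the three sides of a triangle.
\end{proof}

\subsection{Two measures of non-elementarity}

Choose generators $a_1,\dots,a_{2g}$ of $\Gamma$ represented by simple loops, any two of which meet only at the base point and cross there. They come from the $4g$-gon with opposite sides identified. Every element of
$$W=\{a_i\}\cup\{a_ia_j^{\pm1}\ |\ i\neq j\}$$
is represented by a simple closed curve. The \emph{minimal displacement}
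$$r(\rho)=\inf_{y\in\Hh^3}\max_i d(y,\rho(a_i)y)$$
is conjugation-invariant and upper semicontinuous. It satisfies $r(\rho\varphi)\leqslant C_\varphi r(\rho)$ for each $\varphi\in\Mod(S)$. The Bochi-type inequality of Breuillard--Fujiwara \cite{BF} gives a universal constant $C$ with
\begin{equation}\label{bochi}
r(\rho)\leqslant\max_{\gamma\in W}\ell_\rho(\gamma)+C.
\end{equation}

The number $r(\rho)$ compares $\rho$ with bounded representations. To compare it with solvable ones, we use the adjoint representation. By Procesi \cite{Pro}, the ring of equivariant polynomial maps from tuples of $3\times3$ matrices to $3\times 3$ matrices is spanned, over the ring of traces, by finitely many monomials. Hence there is a finite set $W_0\subset\Gamma$, containing the identity, such that for every $w\in\Gamma$,
\begin{equation}\label{procesi}
\Ad\rho(w)=\sum_{v\in W_0}c_{w,v}(\rho)\Ad\rho(v),
\end{equation}
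where each $c_{w,v}$ is a fixed polynomial in traces of $\Ad\rho$. Let $\det$ be a volume form on the $9$-dimensional space $\mathrm{End}(\mathfrak{sl}_2\C)$, and put
$$\eta(\rho)=\max_{v_1,\dots,v_9\in W_0}|\det(\Ad\rho(v_1),\dots,\Ad\rho(v_9))|.$$
This function is continuous and conjugation-invariant. By Burnside's theorem, $\eta(\rho)>0$ exactly when $\Ad\rho$ is irreducible, that is, when $\rho$ preserves neither a point of $\partial\Hh^3$ nor a geodesic.

Let $X_0$ be the point of Teichm\"uller space given by $S$, and let $d_T$ be the Teichm\"uller distance.

\begin{lemma}\label{loss}
There is $C>0$ such that, for all $\rho$ and all $\psi\in\Mod(S)$,
$$\eta(\rho\psi)\leqslant\exp\big(Ce^{2d_T(X_0,\psi X_0)}(1+r(\rho))\big)\,\eta(\rho).$$
\end{lemma}

\begin{proof}
Put $D=d_T(X_0,\psi X_0)$, and let $j$ be the Fuchsian representation of $S$. Wolpert's inequality $\ell(\psi\gamma)\leqslant e^{2D}\ell(\gamma)$ and \eqref{bochi} give $r(j\psi)\leqslant Ce^{2D}$. So $\psi$ is represented by an automorphism sending each element of $W_0$ to a word of length at most $Ce^{2D}$.

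The finitely many coefficients in \eqref{procesi} with $w\in a_i^{\pm1}W_0$ are bounded by $e^{C(1+r(\rho))}$. By induction on the word length $|w|$, the matrix $\Ad\rho(w)$ is a linear combination of the $\Ad\rho(v)$, $v\in W_0$, whose coefficients have absolute sum at most $e^{C|w|(1+r(\rho))}$. The lemma follows by multilinearity of $\det$.
\end{proof}

\subsection{Quadratic differentials}

Let $\cQ$ be the bundle of non-zero holomorphic quadratic differentials over Teichm\"uller space, and write $X(q)$ for the base point of $q$. Let $\mu$ be the Thurston measure on $\ML$. It is $\Mod(S)$-invariant and homogeneous of degree $6g-6$. We use the following classical facts.

\begin{itemize}
\item[(Q1).] The vertical and horizontal laminations $q\mapsto(\lambda^+,\lambda^-)$ identify $\cQ$ with the open set of pairs in $\ML\times\ML$ such that $i(\lambda^+,\zeta)+i(\lambda^-,\zeta)>0$ for all $\zeta\neq0$ \cite{GM}. The area of $q$ is $i(\lambda^+,\lambda^-)=\Ext_{X(q)}(\lambda^+)$, where $\Ext$ is extremal length.
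\item[(Q2).] The Teichm\"uller flow is $g_t(\lambda^+,\lambda^-)=(e^t\lambda^+,e^{-t}\lambda^-)$. The path $X(g_tq)$ is a unit speed geodesic, and $\Ext_X\leqslant e^{2d_T(X,Y)}\Ext_Y$. The group $\Mod(S)$ acts properly discontinuously on $\cQ$.
\item[(Q3).] The measure $m=\mu\times\mu$ on $\cQ$ is a multiple of the Masur--Veech measure (see \cite{ABEM}). It is invariant under $g_t$ and under the rotations $q\mapsto e^{i\theta}q$. The differentials of area at most $A$ have finite measure modulo $\Mod(S)$ \cite{Mas,Vee}.
\item[(Q4).] Almost every lamination is minimal, maximal and uniquely ergodic \cite{Mas,Vee}. We call such laminations \emph{generic}. If $\lambda$ is generic, then $i(\lambda,\zeta)=0$ only when $\zeta$ is a multiple of $\lambda$. So $(\lambda,\zeta)$ and $(\zeta,\lambda)$ belong to $\cQ$ whenever $i(\lambda,\zeta)>0$.
\end{itemize}

For $\cK\subset\cQ$, we denote by $\cK^+$ and $\cK^-$ its two projections to $\ML$. For $B\subset\PML$, we put $\cQ_B=\{q\in\cQ\ |\ [\lambda^+(q)]\in B\}$.

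\begin{lemma}\label{tight}
Let $\cU\subset\cQ$ be compact and $\delta>0$. There is a compact set $\cK\subset\cQ$, with $\cK^-$ consisting of generic laminations, such that
$$m\{q\in\cU\ |\ g_tq\notin\Mod(S)\cK\}\leqslant\delta\quad\text{for all }t.$$
\end{lemma}

\begin{proof}
The projection $\cU\to\cQ/\Mod(S)$ has fibers of bounded cardinality, and its image lies in a flow-invariant set of finite measure. Apply inner regularity in that set, together with (Q3) and (Q4).
\end{proof}

\section{Open sets of Anosov laminations}\label{opensets}

For $\epsilon>0$, consider the non-compact family of representations
$$\cR_\epsilon=\{\rho\ |\ r(\rho)\geqslant\epsilon\ \text{ and }\ \eta(\rho)\geqslant e^{-(1+r(\rho))/\epsilon}\}.$$
The goal of this section is the following uniform statement.

\begin{proposition}\label{holes}
For every $\epsilon>0$, there are finitely many non-empty open subsets of $\PML$ such that, for each $\rho\in\cR_\epsilon$, at least one of them is contained in $\cA(\rho)$.
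\end{proposition}

\subsection{Twisting}

We start from a theorem of Gallo, Kapovich and Marden.

\begin{theorem}[{\cite[Part A]{GKM}}]\label{GKM}
If $\rho$ is non-elementary, then $S$ has a pants decomposition such that $\rho$ maps the fundamental group of each pair of pants isomorphically onto a Schottky group.
\end{theorem}

The next lemma is a version of Baumslag's twisting argument \cite{Bau}.

\begin{lemma}\label{twist}
Let $\rho$ be non-elementary and let $F\subset\Gamma\setminus\{1\}$ be finite. There is $\varphi\in\Mod(S)$ such that $\rho\varphi(w)$ is loxodromic for all $w\in F$.
\end{lemma}

\begin{proof}
Let $\tau$ be the product of the Dehn twists along the curves given by Theorem \ref{GKM}. We show that $\rho\tau^k(w)$ is loxodromic for $w\neq1$ and $k$ large. This is clear if $w$ is conjugate into a pants group.

Otherwise, $\tau^k(w)$ is conjugate to $c_1^k\cdots c_n^kw$. Here $c_1,\dots,c_n$ generate the stabilizers of the successive lifts of pants curves crossed by a fundamental segment of the axis of $w$. Put $c_{n+1}=wc_1w^{-1}$. The elements $c_i$ and $c_{i+1}$ do not commute and lie in a conjugate of one pants group. So their images are loxodromic and have no common fixed point.

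Lift the matrices to $\mathrm{SL}(2,\C)$. Let $z_i$ be the eigenvalue of $\rho(c_i)$ with $|z_i|>1$, and let $\Pi_i$ be the corresponding spectral projection. Then
$$\tr\rho(c_1^k\cdots c_n^kw)=(z_1\cdots z_n)^k\big(\tr(\Pi_1\cdots\Pi_n\rho(w))+o(1)\big).$$
The $\Pi_i$ have rank one, $\Pi_i\Pi_{i+1}\neq0$, and $\Pi_n\rho(w)\Pi_1=\Pi_n\Pi_{n+1}\rho(w)\neq0$. Hence $\tr(\Pi_1\cdots\Pi_n\rho(w))\neq0$, and the left-hand side tends to infinity.
\end{proof}

Fix a generic lamination $\lambda_0$. For $\gamma\in W$, let $\tau_\gamma$ be the Dehn twist along $\gamma$, and fix a subsequential Hausdorff limit $\Lambda_\gamma$ of the supports of $\tau_\gamma^k\lambda_0$ as $k\to\infty$.

The lamination $\Lambda_\gamma$ contains $\gamma$. The leaves of $\tau_\gamma^k\lambda_0$ meet $S\setminus\gamma$ in arcs from finitely many homotopy classes, independent of $k$. These arcs have bounded length outside any collar of $\gamma$, so $\gamma$ is the only minimal sublamination of $\Lambda_\gamma$. Thus $\Lambda_\gamma$ has finitely many other leaves, and each of them spirals to $\gamma$ at both ends.

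\begin{lemma}\label{nearLambda}
Every Hausdorff neighborhood of $\Lambda_\gamma$ contains the supports of all laminations in some non-empty open subset of $\PML$.
\end{lemma}

\begin{proof}
The interior of the neighborhood contains the support of some $\lambda=\tau^k_\gamma\lambda_0$. If $\lambda_n\to\lambda$ in $\PML$, then any Hausdorff limit of the supports of $\lambda_n$ contains the support of $\lambda$. It equals that support by maximality.
\end{proof}

Choose a lift of each non-closed leaf of each $\Lambda_\gamma$. It joins the repelling point of some $\alpha\in\Gamma$ to the attracting point of some $\beta\in\Gamma$, where $\alpha,\beta$ are non-commuting conjugates of $\gamma^{\pm1}$. The group $\langle\alpha,\beta\rangle$ is free of rank $2$, so we can choose a non-trivial element $w_{\alpha,\beta}$ of its second derived subgroup. Let $F$ be the finite set consisting of $W$ and all the $w_{\alpha,\beta}$.

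\subsection{Passing to a limit}

\begin{lemma}\label{limit}
Let $(\rho_n)$ be a sequence in $\cR_\epsilon$. There is a non-empty open subset of $\PML$ that is contained in $\cA(\rho_n)$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Conjugate $\rho_n$ so that $\max_id(o,\rho_n(a_i)o)\leqslant r(\rho_n)+1$. After passing to a subsequence, $r(\rho_n)$ is bounded or tends to infinity. Fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$.

\smallskip
\emph{Step 1. The limit representation.} If $r(\rho_n)$ is bounded, put $s_n=1$, $K=\C$ and $\sigma=\lim_\omega\rho_n$. Then $r(\sigma)\geqslant\epsilon$ and $\eta(\sigma)>0$, so $\sigma$ is non-elementary.

If $r(\rho_n)\to\infty$, put $s_n=r(\rho_n)$. On the ring of complex sequences $z=(z_n)$ with $|z_n|\leqslant e^{O(s_n)}$, set $|z|=\lim_\omega|z_n|^{1/s_n}$. The quotient by the ideal $\{|z|=0\}$ is an algebraically closed field $K$, with a non-archimedean absolute value that is trivial on $\mathbb{Q}$. The sequence $(\rho_n)$ defines a representation $\sigma:\Gamma\to\PSL(2,K)$.

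In both cases, with the operator norm over $\C$ and the maximum norm otherwise,
\begin{equation}\label{distlimit}
\lim_\omega\ s_n^{-1}d(o,\rho_n(w)o)=2\log\Vert\sigma(w)\Vert\quad\text{for all }w\in\Gamma.
\end{equation}

\smallskip
\emph{Step 2. A good marking.} We claim that there are $\varphi\in\Mod(S)$ and $\gamma\in W$ such that $\sigma\varphi(w)\neq1$ for all $w\in F$, and $\sigma\varphi(\gamma)$ has an eigenvalue $z$ with $|z|>1$. For $K=\C$, this is Lemma \ref{twist}.

Suppose that $K$ is non-archimedean. One of the determinants defining $\eta$ has absolute value at least $e^{-1/\epsilon}$ at $\sigma$, so $\Ad\sigma$ spans the full matrix algebra. By \eqref{bochi}, some trace $t$ of $\sigma$ has $|t|>1$. In particular, $t$ is transcendental over $\mathbb{Q}$. The matrix entries of $\sigma$ generate a finitely generated field, which we can embed in $\C$ so that $t$ has modulus greater than $2$. The resulting complex representation has a loxodromic element and an irreducible adjoint representation, so it is non-elementary. Lemma \ref{twist} now gives $\varphi$ with $\sigma\varphi(w)\neq1$ for all $w\in F$.

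Since $r(\rho_n\varphi)\geqslant s_n/C_{\varphi^{-1}}$, inequality \eqref{bochi} gives $\gamma\in W$ with $\lim_\omega\ell_{\rho_n\varphi}(\gamma)/s_n>0$. Then $|\tr\sigma\varphi(\gamma)|>1$, which proves the claim.

As $\cA(\rho_n)=\varphi\cA(\rho_n\varphi)$, we may replace $\rho_n$ and $\sigma$ by $\rho_n\varphi$ and $\sigma\varphi$. Equation \eqref{distlimit} still holds.

\smallskip
\emph{Step 3. The leaves of $\Lambda_\gamma$.} Let $(\alpha,\beta)$ be the pair attached to a non-closed leaf of $\Lambda_\gamma$. Since $\sigma(w_{\alpha,\beta})\neq1$, the group $\sigma\langle\alpha,\beta\rangle$ is not metabelian. So $\sigma(\alpha)$ and $\sigma(\beta)$ have no common eigenline. The product of their dominant spectral projections is therefore non-zero, and
$$\log\Vert\sigma(\alpha^i\beta^j)\Vert=(i+j)\log|z|+O(1)\quad\text{for all }i,j\geqslant0.$$
The lifted leaf is at finite Hausdorff distance from $\{\alpha^{-i}x_0\}_{i\geqslant0}\cup\{\beta^jx_0\}_{j\geqslant0}$, and $d(\alpha^{-i}x_0,\beta^jx_0)=(i+j)\ell(\gamma)+O(1)$. Put $\kappa=2\log|z|/\ell(\gamma)>0$. Since $\Lambda_\gamma$ has finitely many leaves, there is $C_0$ such that
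\begin{equation}\label{affine}
\big|\,2\log\Vert\sigma(u_x^{-1}u_y)\Vert-\kappa\,d(x,y)\big|\leqslant C_0
\end{equation}
whenever $x,y\in\widetilde S$ lie within distance $1$ of a single lifted leaf of $\Lambda_\gamma$.

\smallskip
\emph{Step 4. Back to $\rho_n$.} Choose $L$ with $\kappa L\geqslant4(C_0+1)+10$. Let $P$ be the closed invariant set of geodesics all of whose segments of length $2L$ lie within distance $1$ of some lifted leaf of $\Lambda_\gamma$.

Only finitely many elements $u_x^{-1}u_y$ occur with $d(x,y)\leqslant2L$. By \eqref{distlimit} and \eqref{affine}, for $\omega$-almost every $n$ we have
$$\big|s_n^{-1}d(\rho_n(u_x)o,\rho_n(u_y)o)-\kappa\,d(x,y)\big|\leqslant C_0+1$$
for all $x,y$ at distance at most $2L$ on a geodesic of $P$. Take points $x$ spaced by $L$ along such a geodesic. Their images $\rho_n(u_x)o$ satisfy the hypotheses of Lemma \ref{localglobal} with $A=\frac32s_n(C_0+1)$. Hence $\rho_n$ satisfies \eqref{qg} on $P$.

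Finally, $P$ contains all leaves of all geodesic laminations sufficiently close to $\Lambda_\gamma$. Lemma \ref{nearLambda} gives the required open set, which does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holes}]
Let $\cN_1,\cN_2,\dots$ be a basis of non-empty open subsets of $\PML$. If the proposition fails, there is $\rho_n\in\cR_\epsilon$ such that $\cA(\rho_n)$ contains none of $\cN_1,\dots,\cN_n$. This contradicts Lemma \ref{limit}.
\end{proof}

We will also need a weaker statement that involves no condition on $\eta$.

\begin{lemma}\label{testcurves}
For every $\epsilon>0$, there are $c>0$ and a finite set $W_\epsilon$ of simple closed curves such that each $\rho$ with $r(\rho)\geqslant\epsilon$ satisfies $\ell_\rho(\gamma)\geqslant c\,r(\rho)$ for some $\gamma\in W_\epsilon$.
\end{lemma}

\begin{proof}
Otherwise there are $\rho_n$ with $r(\rho_n)\geqslant\epsilon$ and $\ell_{\rho_n}(\gamma)/r(\rho_n)\to0$ for every simple closed curve $\gamma$. By \eqref{bochi}, $r(\rho_n)$ is bounded. Up to conjugation and extraction, $\rho_n$ converges to some $\sigma$ with $r(\sigma)\geqslant\epsilon$ and with no loxodromic simple closed curve. By Theorem \ref{GKM}, $\sigma$ is elementary.

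If $\sigma$ fixes a point at infinity, then the generators preserve the horospheres centered there, and $r(\sigma)=0$. If $\sigma$ preserves a geodesic, then no element of $W$ translates along it. The generators then fix a common point of this geodesic. In all cases $r(\sigma)=0$, a contradiction.
\end{proof}

\section{The energy along Teichm\"uller discs}\label{energy}

Let $\rho$ be non-elementary. For $X$ in Teichm\"uller space, let $E_\rho(X)$ be the infimum of $\int_X|df|^2$ over $\rho$-equivariant maps $f:\widetilde X\to\Hh^3$. It is attained by a unique harmonic map \cite{Don}, and it is a positive smooth function of $X$ (see \cite{EL,Sle}). We write $E_\rho(q)=E_\rho(X(q))$. Then $E_\rho(\varphi q)=E_{\rho\varphi}(q)$, and the following standard estimates hold.

\begin{itemize}
\item[(E1).] $E_\rho(X)\leqslant e^{2d_T(X,Y)}E_\rho(Y)$.
\item[(E2).] $\ell_\rho(\gamma)^2\leqslant\Ext_X(\gamma)E_\rho(X)$ for every simple closed curve $\gamma$.
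\item[(E3).] For $X$ in a fixed compact set, $C^{-1}r(\rho)^2\leqslant E_\rho(X)\leqslant Cr(\rho)^2$, where $C$ is independent of $\rho$.
\end{itemize}

For (E2), use the conformal metric $|df|\,|dz|$ in the definition of extremal length. The upper bound in (E3) follows by extending an orbit map over a fixed triangulation. The lower bound holds because, by the Bochner formula, the harmonic map is $C\sqrt{E_\rho(X)}$-Lipschitz.

\begin{theorem}[Kim--Wan--Zhang \cite{KWZ}]\label{KWZ}
The function $1/E_\rho$ is superharmonic on every Teichm\"uller disc.
\end{theorem}

The result in \cite{KWZ} is stated for maps into a manifold. We recall the second variation computation, to make clear that it applies equally to equivariant maps.

\begin{proof}
Let $z$ be a natural coordinate of a quadratic differential, and parametrize the disc by the conformal structures with coordinate $z+s\bar z$, $|s|<1$. Let $\langle\cdot,\cdot\rangle$ be the complex bilinear extension of the metric of $\Hh^3$. Up to a constant factor, the energy of a map $f$ is
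$$\mathcal E(s,f)=(1-|s|^2)^{-1}\int|f_{\bar z}-sf_z|^2.$$
Let $f^s$ be the harmonic map and $E(s)=\mathcal E(s,f^s)$. Put $f=f^0$ and $v=\partial_sf^s|_{s=0}$. At $s=0$ we have $E_s=-\int\langle f_z,f_z\rangle$.

Let $I$ be the index form of $f$. Differentiating the harmonicity equation gives
$$I(v,w)=2\int\langle\nabla_zw,f_z\rangle\ \text{ for all }w,\qquad E_{s\bar s}=2E-I(v,\bar v).$$
Since $\Hh^3$ has non-positive complex sectional curvature, the formula of Micallef--Moore \cite{MM} gives $I(v,\bar v)\geqslant2\Vert\nabla_z\bar v\Vert^2$. Harmonicity gives $\int\langle\nabla_z\bar v,f_{\bar z}\rangle=0$. So, for every $c\in\C$,
$$I(v,\bar v)=2\int\langle\nabla_z\bar v,f_z-cf_{\bar z}\rangle\leqslant\sqrt{2I(v,\bar v)}\ \Vert f_z-cf_{\bar z}\Vert.$$
The minimum of $\Vert f_z-cf_{\bar z}\Vert^2$ is $E-|E_s|^2/E$. Hence $E_{s\bar s}\geqslant2|E_s|^2/E$, which says that $(1/E)_{s\bar s}\leqslant0$. Any point of the disc can be taken as its center.
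\end{proof}

\begin{proposition}\label{potential}
Let $\rho$ be non-elementary and let $\cU\subset\cQ$ be compact.
\begin{itemize}
\item[(1).] There is $C>0$ such that $m\{q\in\cU\ |\ E_\rho(g_tq)<\epsilon\}\leqslant C\epsilon$ for all $t,\epsilon>0$.
\item[(2).] As $T\to\infty$,
$$2\int_\cU\log E_\rho(g_Tq)\,dm\geqslant\int_0^T\!\!\int_\cU\big(\partial_t\log E_\rho(g_tq)\big)^2\,dm\,dt-o(T).$$
\end{itemize}
\end{proposition}

\begin{proof}
Fix $q$, and put $v(t,\theta)=\log E_\rho(g_te^{i\theta}q)$. Here $(t,\theta)$ are polar coordinates on a Teichm\"uller disc, of curvature $-4$. By Theorem \ref{KWZ}, the mean of $e^{-v(t,\cdot)}$ is at most $1/E_\rho(q)$. Markov's inequality and the rotation invariance of $m$ give (1).

Theorem \ref{KWZ} also says that $\Delta v\geqslant|\nabla v|^2$. Therefore
$$v_{tt}+2\coth(2t)\,v_t+\frac{4v_{\theta\theta}}{\sinh^2(2t)}\geqslant v_t^2.$$
Multiply by a smooth function $\chi(\theta)\geqslant0$, and integrate over $\theta$ and over $t\in[1,T]$. By (E1), $|v_t|\leqslant2$ and $|v|\leqslant2t+C$. So the first term contributes $O(1)$. The third also contributes $O(1)$, after two integrations by parts in $\theta$. We obtain
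$$2\int\chi\,v(T,\theta)\,d\theta\geqslant\int_0^T\!\!\int\chi\,v_t^2\,d\theta\,dt-O_\chi(1).$$
Replacing $\chi$ by the indicator function of a measurable set $\Theta$ changes both sides by at most $CT\Vert\chi-\mathbf 1_\Theta\Vert_{L^1}$. Hence the inequality holds for $\mathbf 1_\Theta$, with error $o(T)$. Take $\Theta=\{\theta\ |\ e^{i\theta}q\in\cU\}$ and integrate over $q$ in the union of the rotations of $\cU$. Rotation invariance and dominated convergence give (2).
\end{proof}

\section{Changing the vertical lamination}\label{transport}

The following lemma plays the role of the Lebesgue density theorem along Teichm\"uller rays. At a large time, we may keep the horizontal lamination and replace the vertical one by a lamination in a prescribed set, read in the current marking. With high probability, the new vertical lamination still belongs to $B$.

\begin{lemma}\label{density}
Let $B\subset\PML$ be a compact set of generic laminations. Let $\cU\subset\cQ_B$, $\cK\subset\cQ$ and $N\times V\subset\cQ$ be compact, with $\mu(N)>0$. Put $\cK_V=\{q\in\cK\ |\ \lambda^-(q)\in V\}$. Then there are a compact set $\cU'\subset\cQ_B$, a constant $C$ and a sequence $\delta_n\to0$ such that, for all $\cS\subset\Mod(S)$ and $n\in\mathbb{N}$,
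$$m\{q\in\cU\ |\ g_nq\in\cS\,\cK_V\}\leqslant C\,m\{q\in\cU'\ |\ g_nq\in\cS\,(N\times V)\}+\delta_n.$$
\end{lemma}

\begin{proof}
Fix $n$. For $\varphi\in\cS$, put
$$A_\varphi=\{q\in\cU\ |\ g_nq\in\varphi\cK_V\},\qquad A'_\varphi=(e^{-n}\varphi N)\times A_\varphi^-.$$
Since $A_\varphi\subset(e^{-n}\varphi\cK^+)\times A_\varphi^-$, invariance and homogeneity of $\mu$ give
$$m(A_\varphi)\leqslant\frac{\mu(\cK^+)}{\mu(N)}\,m(A'_\varphi).$$
Moreover, $g_nA'_\varphi\subset\varphi(N\times V)$. By proper discontinuity, the sets $A'_\varphi$ overlap with multiplicity bounded independently of $n$. Hence
\begin{equation}\label{overlap}
m\Big(\bigcup_{\varphi\in\cS}A_\varphi\Big)\leqslant C\,m\Big(\bigcup_{\varphi\in\cS}A'_\varphi\Big).
\end{equation}

We now locate the sets $A'_\varphi$. Let $(\xi,\lambda^-)\in A'_\varphi$, and choose $q=(\lambda^+,\lambda^-)\in A_\varphi$. We have $\varphi^{-1}e^n\xi\in N$, $\varphi^{-1}e^{-n}\lambda^-\in V$ and $\varphi^{-1}g_nq\in\cK$. By compactness and (Q2),
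$$i(\xi,\lambda^+)\leqslant Ce^{-2n},\qquad i(\xi,\lambda^-)\geqslant C^{-1},\qquad\Ext_{X(q)}(\xi)\leqslant\Ext_{X(g_nq)}(e^n\xi)\leqslant C.$$
Thus, for a constant $C_1$ independent of $n$ and $\varphi$, the set $A'_\varphi$ is contained in
\begin{multline*}
\cU_n=\Big\{(\xi,\lambda^-)\in\ML\times\cU^-\ \Big|\ \Ext_{X_0}(\xi)\leqslant C_1,\ i(\xi,\lambda^-)\geqslant C_1^{-1},\\
\min_{\lambda\in\cU^+}i(\xi,\lambda)\leqslant C_1e^{-2n}\Big\}.
\end{multline*}
These sets are compact and decreasing. Let $\cU'$ be their intersection. If $(\xi,\lambda^-)\in\cU'$, then $i(\xi,\lambda)=0$ for some $\lambda\in\cU^+$. By (Q4), $[\xi]=[\lambda]\in B$ and $(\xi,\lambda^-)\in\cQ$. So $\cU'$ is a compact subset of $\cQ_B$. The lemma follows from \eqref{overlap}, with $\delta_n=C\,(\mu\times\mu)(\cU_n\setminus\cU')$.
\end{proof}

\section{Growth of the energy}\label{growth}

Throughout this section, $\rho$ is non-elementary and $B\subset\PML$ is a compact set of generic laminations.

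\subsection{Exponential growth}

\begin{proposition}\label{fast}
If $B$ has positive measure, then there is a compact set $\cU'\subset\cQ_B$ such that
$$\liminf_{T\to\infty}\frac1T\int_{\cU'}\log E_\rho(g_Tq)\,dm>0.$$
\end{proposition}

\begin{proof}
Choose a compact set $\cU\subset\cQ_B$ with $m(\cU)>0$. Let $\cK$ be given by Lemma \ref{tight} with $\delta=m(\cU)/4$. By Proposition \ref{potential} (1) and (E3), there is $\epsilon>0$ with the following property. For each $n$, the points $q\in\cU$ such that $g_nq\in\varphi\cK$ for some $\varphi$ with $r(\rho\varphi)\geqslant\epsilon$ have measure at least $m(\cU)/2$. By Lemma \ref{testcurves}, every such $\varphi$ belongs to one of the sets
$$\cS_\gamma=\{\varphi\in\Mod(S)\ |\ \ell_{\rho\varphi}(\gamma)\geqslant c\,r(\rho\varphi)\},\qquad\gamma\in W_\epsilon.$$

Let $\gamma\in W_\epsilon$ and $\lambda\in\cK^-$. Since $\lambda$ is generic, $q_0=(\gamma,\lambda)$ belongs to $\cQ$. For $\varphi\in\cS_\gamma$ and $L>0$, the estimates (E3) and (E2) give
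$$E_{\rho\varphi}(q_0)\leqslant C(q_0)\,r(\rho\varphi)^2,\qquad E_{\rho\varphi}(g_Lq_0)\geqslant\frac{c^2e^{2L}}{i(\gamma,\lambda)}\,r(\rho\varphi)^2.$$
So we can choose $L$, independent of $\varphi$, such that $E_{\rho\varphi}(g_Lq_0)\geqslant e^3E_{\rho\varphi}(q_0)$. By (E1), there is a compact neighborhood $N\times V\subset\cQ$ of $q_0$ such that
\begin{equation}\label{jump}
\log E_\rho(g_Lq)-\log E_\rho(q)\geqslant1\quad\text{for all }q\in\cS_\gamma\,(N\times V).
\end{equation}

For each $\gamma\in W_\epsilon$, finitely many of the sets $V$ cover $\cK^-$. Apply Lemma \ref{density} to each of the resulting boxes $N\times V$, with $\cS=\cS_\gamma$. Let $\cU'$ be the union of the compact sets obtained, and let $L_0$ be the largest of the times $L$. There is $c'>0$ such that, for all large $n$, one of the boxes satisfies
$$m\{q\in\cU'\ |\ g_nq\in\cS_\gamma\,(N\times V)\}\geqslant c'.$$
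By \eqref{jump} and the Cauchy--Schwarz inequality,
$$\int_n^{n+L_0}\!\!\int_{\cU'}\big(\partial_t\log E_\rho(g_tq)\big)^2\,dm\,dt\geqslant\frac{c'}{L_0}.$$
Sum over $n$ and apply Proposition \ref{potential} (2).
\end{proof}

\subsection{Subexponential growth outside $\cA(\rho)$}

\begin{lemma}\label{rare}
Suppose that $B\cap\cA(\rho)=\emptyset$. Let $\cU\subset\cQ_B$ and $\cK\subset\cQ$ be compact, and let $\epsilon>0$. Then
$$\lim_{n\to\infty}m\{q\in\cU\ |\ g_nq\in\varphi\cK\text{ for some }\varphi\text{ with }\rho\varphi\in\cR_\epsilon\}=0.$$
\end{lemma}

\begin{proof}
By Proposition \ref{holes}, it suffices to prove that $m\{q\in\cU\ |\ g_nq\in\cS\,\cK\}\to0$, where $\cS=\{\varphi\ |\ \cN\subset\cA(\rho\varphi)\}$ and $\cN\subset\PML$ is a fixed non-empty open set.

For each $\lambda\in\cK^-$, choose a generic $\xi$ with $[\xi]\in\cN$ and $[\xi]\neq[\lambda]$. By (Q4), $(\xi,\lambda)$ has a compact neighborhood $N\times V\subset\cQ$ such that $N$ projects into $\cN$. Finitely many of these sets $V$ cover $\cK^-$.

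If $g_nq\in\varphi(N\times V)$ with $\varphi\in\cS$, then $[\lambda^+(q)]\in\varphi\cN\subset\cA(\rho)$, so $q\notin\cQ_B$. Hence, for each box, the set on the right-hand side of Lemma \ref{density} is empty.
\end{proof}

\begin{proposition}\label{slow}
If $B\cap\cA(\rho)=\emptyset$, then every compact set $\cU\subset\cQ_B$ satisfies
$$\limsup_{T\to\infty}\frac1T\int_\cU\log E_\rho(g_Tq)\,dm\leqslant0.$$
\end{proposition}

\begin{proof}
Fix $\delta>0$. Let $\cK$ be the union of $\cU$ and the compact set given by Lemma \ref{tight}. The constants $C$ below may depend on $\cK$ and $\rho$.

For $q\in\cU$, call an integer $n\geqslant0$ a \emph{return} if $g_nq\in\Mod(S)\cK$. At each return, choose $\varphi_n$ with $g_nq\in\varphi_n\cK$, measurably in $q$ and with $\varphi_0=1$. Put
$$r_n=r(\rho\varphi_n),\qquad Z_n=\max\{1+r_n,\ -\log\eta(\rho\varphi_n)\},\qquad\vartheta_n=\frac{1+r_n}{Z_n}\in(0,1].$$
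The numbers $Z_n$ are finite because $\rho$ is non-elementary. When $n$ is not a return, put $\vartheta_n=0$.

We first claim that
\begin{equation}\label{theta}
\lim_{n\to\infty}\int_\cU\vartheta_n\,dm=0.
\end{equation}
Let $\epsilon>0$. If $\vartheta_n\geqslant\epsilon$, then either $r_n<\epsilon$ or $\rho\varphi_n\in\cR_\epsilon$. The first event has measure at most $C\epsilon^2$, by (E3) and Proposition \ref{potential} (1). The measure of the second tends to $0$ by Lemma \ref{rare}. This proves \eqref{theta}.

Next, let $n$ and $n'=n+h$ be consecutive returns, and put $\psi=\varphi_{n'}^{-1}\varphi_n$. Then $d_T(X_0,\psi X_0)\leqslant h+C$. Lemma \ref{loss}, applied to $\rho\varphi_{n'}$ and $\psi$, gives
$$-\log\eta(\rho\varphi_{n'})\leqslant-\log\eta(\rho\varphi_n)+Ce^{2h}(1+r_{n'}).$$
By (E1) and (E3), we also have $r_{n'}\leqslant Ce^hr_n$. Therefore $Z_{n'}\leqslant Z_n(1+Ce^{3h}\vartheta_n)$, and
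$$\log Z_{n'}-\log Z_n\leqslant3(h-1)+\log(1+Ce^3\vartheta_n)\leqslant3(h-1)+C\vartheta_n.$$
Note that $h-1$ is the number of non-returns between $n$ and $n'$.

Sum this inequality up to the last return $n\leqslant T$. By (E1) and (E3), we have $\frac12\log E_\rho(g_Tq)\leqslant\log Z_n+(T-n)+C$. Hence
$$\tfrac12\log E_\rho(g_Tq)\leqslant C+3\,\#\{k\leqslant T\ |\ k\text{ is not a return}\}+C\sum_{k\leqslant T}\vartheta_k.$$
Integrate over $\cU$ and divide by $T$. By the choice of $\cK$ and by \eqref{theta}, the upper limit in the statement is at most $6\delta$. Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{MT1}]
The implication (2)$\Rightarrow$(3) follows from (Q4), and (3)$\Rightarrow$(1) is Proposition \ref{converse}.

Let $\rho$ be non-elementary, and suppose that $\PML\setminus\cA(\rho)$ has positive measure. By (Q4) and inner regularity, it contains a compact set $B$ of generic laminations with positive measure. The set $\cU'$ given by Proposition \ref{fast} then contradicts Proposition \ref{slow}. This proves (1)$\Rightarrow$(2).
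\end{proof}

\section{Applications and examples}\label{applications}

\subsection{Simple closed curves and energy}

\begin{proof}[Proof of Corollary \ref{MT2}]
If $\rho$ is Anosov over $\cN$, then \eqref{qg} gives $c>0$ such that $\ell_\rho(\gamma)\geqslant c\,\ell(\gamma)$ for all simple closed geodesics $\gamma$ with $[\gamma]\in\cN$.

(1). By Mirzakhani \cite{Mir}, the curves of $\Mod(S)\gamma_0$ of length at most $L$ equidistribute in $\PML$, as $L\to\infty$, towards a probability measure $\nu$ in the Lebesgue class. By Theorem \ref{MT1}, there is a finite union $\cN$ of open sets over which $\rho$ is Anosov, such that $\nu(\cN)\geqslant1-\epsilon$. Then $\rho$ is Anosov over $\cN$. Since $\cN$ is open, the lower limit of the proportion of curves lying in $\cN$ is at least $\nu(\cN)$.

(2). The upper bound is (E1). Let $X_t=X(g_tq)$, with $[\lambda^+(q)]\in\cA(\rho)$. Approximate $\lambda^+=\lambda^+(q)$ by weighted simple closed curves, and pass to the limit in (E2). We obtain
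\[E_\rho(X_t)\geqslant\frac{c^2\ell(\lambda^+)^2}{\Ext_{X_t}(\lambda^+)}=\frac{c^2\ell(\lambda^+)^2}{i(\lambda^+,\lambda^-)}\,e^{2t}.\qedhere\]
\end{proof}

\subsection{Representations that are Anosov over a fixed lamination}

By the stability theorem of \cite{Wang}, the set of pairs $(\rho,\lambda)$ with $\lambda\in\cA(\rho)$ is open. Theorem \ref{MT1} and Fubini's theorem give the following.

\begin{corollary}
Let $\nu$ be a $\sigma$-finite Borel measure on the space of non-elementary representations. For almost every $\lambda\in\PML$, the representations that are Anosov over $\lambda$ form an open set of full $\nu$-measure.
\end{corollary}

This applies to the Lebesgue measure class on each component of $\mathrm{Hom}(\Gamma,\PSL(2,\C))$ and of $\mathrm{Hom}(\Gamma,\PSL(2,\mathbb{R}))$. So the theory of \cite{MMMZ} in dimension $2$, for a single typical lamination, already covers almost all representations.

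\subsection{The exceptional set}

\begin{example}
If $\rho$ sends a simple closed curve $\gamma$ to an elliptic, parabolic or trivial element, then $[\gamma]\notin\cA(\rho)$. If $\rho$ is the fiber group of a hyperbolic mapping torus, then the two invariant laminations of the monodromy lie outside $\cA(\rho)$, although every closed curve is loxodromic. So full measure cannot be replaced by all of $\PML$ in Theorem \ref{MT1}.
\end{example}

\begin{example}
Let $f:S\to M$ be any map to an orientable hyperbolic $3$-manifold such that $f_*(\Gamma)$ is non-elementary. The kernel of $f_*$ may contain infinitely many simple closed curves, as it does for a Heegaard surface. By Theorem \ref{MT1}, the closure of this set of curves in $\PML$ has measure zero. Moreover, for almost every lamination, a lift of $f$ sends the lifted leaves to uniform quasi-geodesics of $\Hh^3$.
\end{example}

\end{document}
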